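# Hölder continuity of topological entropy for smooth surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The topological entropy of $C^\infty$ surface diffeomorphisms is continuous, by theorems of Katok, Yomdin and Newhouse. We prove that it is locally Hölder continuous wherever it is positive. The same holds for the real Hénon family, for $C^r$ surface diffeomorphisms with large entropy, and for entropy-dominant diffeomorphisms in any dimension. We also prove that the entropy at scale $\varepsilon$ converges at a polynomial rate, and that measures of maximal entropy are Hölder stable. The method extends the pressure-duality approach of Rühr and Sarig from perturbations of the potential to perturbations of the map.

## 1. Introduction

### Previous results

Topological entropy is continuous on the space of $C^\infty$ diffeomorphisms of a closed surface [Ka, Yo1, Ne]. Burguet [Bu] extended this to $C^r$ surface diffeomorphisms with large entropy. Recently Burguet, Liao and Tong [BLT] proved continuity for "entropy-dominant" diffeomorphisms in any dimension, together with stability of the measures of maximal entropy (MMEs). None of these results gives a rate.

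The problem of finding a modulus of continuity goes back to Yomdin [Yo2]. For analytic surface diffeomorphisms he showed that the entropy at scale $\varepsilon$ is within $C\log|\log\varepsilon|/|\log\varepsilon|$ of the entropy, and he derived semicontinuity moduli from this. Burguet, Liao and Yang [BLY] extended the bound to an ultradifferentiable class. Both papers estimate local entropy, which can decay arbitrarily slowly for $C^\infty$ maps [BLY], so that route cannot give a power law. Hölder estimates are known for certain one-dimensional families [Gu, BR]. To my knowledge, none was known for general surface diffeomorphisms or for the Hénon family.

### New results

Let $M$ be a closed Riemannian manifold, $1<r\le\infty$ and $f\in\mathrm{Diff}^r(M)$. Fix a compact set $V\subset M$, put $K_g=\bigcap_{n\in\mathbb Z}g^nV$ for diffeomorphisms $g$, and assume $K_f\subset\operatorname{int}V$. The main case is $V=M$.

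For a continuous map $g$, let $\mathcal M(g)$ be the set of invariant probability measures carried by $V$. Put
$$P(g,\psi)=\sup_{\nu\in\mathcal M(g)}\Big(h(g,\nu)+\int\psi\,d\nu\Big),\qquad h(g)=P(g,0),$$
$$P_\varepsilon(g,\psi)=\limsup_{n\to\infty}\frac1n\log\sup_E\sum_{x\in E}\exp\sum_{i<n}\psi(g^ix),$$
where $E$ runs over the $(n,\varepsilon)$-separated subsets of $\bigcap_{0\le i<n}g^{-i}V$. For $V=M$, $h(g)$ is the topological entropy. Misiurewicz's proof of the variational principle [Wa, Theorem 9.10] gives $P_\varepsilon\le P$, because the measure it constructs is carried by $V$.

Write $d(g,g')=\sup_xd(gx,g'x)$ and $\lambda_i(f)=\lim\frac1n\log\sup_x\|\wedge^iDf^n_x\|$. We consider two cases.

* **(a)** $\dim M=2$ and $h(f)>\lambda_1(f)/r$. For $r=\infty$ this means $h(f)>0$.
* **(b)** $r=\infty$, $V=M$, and $f$ is *entropy-dominant*: $h(f)$ exceeds the second largest of $\lambda_0(f)=0,\lambda_1(f),\dots,\lambda_{\dim M-1}(f)$.

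**Theorem 1.** *In cases (a) and (b) there are a $C^r$ neighbourhood $\mathcal U$ of $f$ and constants $C,\alpha,\delta_0,t_0>0$ with the following property. Let $g\in\mathcal U$, let $g':M\to M$ be continuous, and let $\varepsilon>0$ satisfy $\varepsilon+d(g,g')\le\delta_0$. If $\|\psi\|_\infty+\operatorname{Lip}\psi\le t_0$, then*
$$P(g,\psi)\le P_\varepsilon(g',\psi)+C\big(\varepsilon+d(g,g')\big)^\alpha. \tag{1}$$
*In particular,*
$$|h(g)-h(g')|\le C\,d(g,g')^\alpha\qquad\text{for all }g,g'\in\mathcal U,$$
*and $0\le h(g)-P_\varepsilon(g,0)\le C\varepsilon^\alpha$ for $g\in\mathcal U$ and $\varepsilon\le\delta_0$.*

**Corollary.** *The entropy of the Hénon map $(x,y)\mapsto(a-x^2-by,\,x)$ on its set of bounded orbits is a locally Hölder function of $(a,b)$ on the set where $b\ne0$ and the entropy is positive.*

Indeed, for nearby parameters all bounded orbits lie in the interior of one closed disc $V$. By the disc theorem, the restrictions to $V$ extend to a smooth family of diffeomorphisms of $S^2$, and case (a) applies.

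Let $W_1$ denote the Wasserstein distance. Let $S^+(g,\nu)$ and $-S^-(g,\nu)$ be the integrated sums of the positive and of the negative Lyapunov exponents.

**Theorem 2.** *Assume (a) or (b) with $V=M$, and let $\mathcal E$ be the set of MMEs of $f$. There are $C,\alpha,\alpha'>0$ such that for all $g\in\mathcal U$ and $\nu\in\mathcal M(g)$,*
$$W_1(\nu,\mathcal E)\le C\sqrt{h(g)-h(g,\nu)+d(f,g)^\alpha}. \tag{2}$$
*If $\nu$ is an MME of $g$, then some $\mu\in\mathcal E$ satisfies*
$$W_1(\nu,\mu)+|S^\pm(g,\nu)-S^\pm(f,\mu)|\le C\,d(f,g)^{\alpha'}.$$

Section 8 shows, by examples with $V\neq M$, that the exponent in Theorem 1 cannot be chosen independently of $f$, and that positive entropy is necessary.

### Method

Rühr and Sarig [RS] study Markov shifts that are strongly positively recurrent (SPR), meaning that long excursions carry strictly less than full entropy. They turn this gap into a pressure estimate that is uniform on a ball of potentials. They then obtain estimates on invariant measures by Legendre duality.

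We follow this plan with a pressure estimate that is also uniform in the map (Proposition 9). With the zero potential, it gives Hölder continuity of entropy. With a potential supported on long excursions, it gives uniform exponential tails. Dualizing over Lipschitz potentials gives (2).

Buzzi, Crovisier and Sarig [BCS1, BCS2] discovered that SPR for diffeomorphisms follows from continuity of Lyapunov exponents; see also [BLuY]. They obtained exponential tails and the Rühr–Sarig inequality for each fixed map, using a Markov coding that depends on the map. To get uniformity we replace the coding by loop erasure in a graph with a fixed number of vertices. Our charts and shadowing lemma are quantitative versions of those of Pesin and Katok [Ka].

Beyond classical ergodic theory, Theorem 1 uses only [Bu] in case (a), and the preprint [BLT] in case (b). Theorem 2 also uses [BCS2].

## 2. The qualitative input

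Call a sequence $(g_j,\nu_j)$ *maximizing* if $g_j\to f$ in $C^r$, the measures $\nu_j\in\mathcal M(g_j)$ are ergodic and converge weakly to some $\mu$, and $\liminf h(g_j,\nu_j)\ge h(f)$.

**Lemma 3.** *There are $\chi>0$ and $k,l\ge1$ with $k+l=\dim M$ such that every maximizing sequence has the following properties.*

1. *For large $j$, the measure $\nu_j$ has $k$ positive and $l$ negative exponents.*
2. *$\mu$-almost every point has $k$ exponents $\ge\chi$ and $l$ exponents $\le-\chi$.*
3. *$S^\pm(g_j,\nu_j)\to S^\pm(f,\mu)$.*

*Proof.* Since $S^+-S^-=\int\log|\det Dg|\,d\nu$, it suffices to treat $S^+$ in item 3.

*Case (a).* Item 1 follows from Ruelle's inequality. Let $\hat\nu_j^+$ be the lift of $\nu_j$ to the unstable directions in $\mathbb PTM$, and pass to a subsequence with $\hat\nu_j^+\to\hat\mu$. The Main Theorem of [Bu] states that for every $s>\lambda_1(f)/r$ there is a decomposition
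$$\hat\mu=(1-\beta)\hat\mu_0+\beta\hat\mu_1^+,\qquad\text{with}\qquad \limsup_j h(g_j,\nu_j)\le\beta h(f,\mu_1)+(1-\beta)s.$$
Here $\beta\in[0,1]$, the measure $\hat\mu_0$ is invariant, and $\hat\mu_1^+$ is the unstable lift of an $f$-invariant measure $\mu_1$.

Take $s<h(f)$. If $\beta>0$ then $\mu_1\in\mathcal M(f)$, so $h(f,\mu_1)\le h(f)$. This forces $\beta=1$, $\mu_1=\mu$ and $h(f,\mu)=h(f)$. Integrating $\log\|Dg_j|_E\|$ against $\hat\nu_j^+$ gives item 3. Almost every ergodic component of $\mu$ has entropy $h(f)$, so Ruelle's inequality gives item 2 with $\chi=h(f)$.

*Case (b).* By [BLT, Theorem B], $h$ is continuous at $f$, the limit $\mu$ is an MME, and $S^+(g_j,\nu_j)\to S^+(f,\mu)$.

Let $k$ maximize $\lambda_k(f)$, and choose $\chi>0$ with $h(f)>\lambda_i(f)+\chi$ for all $i\ne k$. Each $\lambda_i$ is upper semicontinuous. So for $\nu_j$ with $j$ large, and for almost every ergodic component of $\mu$, the entropy exceeds $\lambda_i+\chi$ for all $i\neq k$. By Ruelle's inequality such a measure has exactly $k$ positive exponents. Comparing their sum with $\lambda_{k-1}$ and $\lambda_{k+1}$ shows that the $k$-th exponent exceeds $\chi$ and the next one is below $-\chi$. If $k+1=\dim M$, use Ruelle's inequality for the inverse map in the last step. ∎

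The proof of Theorem 1 uses (a) and (b) only through Lemma 3 and the inequality $h(f)>0$.

Put $\gamma=\min(1,r-1)$ and $q=2+2/\gamma$. We take $\mathcal U$ small enough that the $C^{1+\gamma}$ norms of $g$ and the norms $\|Dg^{-1}\|$ are bounded on $\mathcal U$, and that $K_g$ stays a definite distance from $M\setminus V$. **The constants $C,c>0$ depend only on $f$, $V$ and $r$**, and may change from line to line.

## 3. A defect function

For $g\in\mathcal U$ put $\Phi_n=\Phi_n^++\Phi_n^-$, where
$$\Phi_n^+(x)=\max\{\log\|\wedge^kDg_x^n\|,\ \log\|\wedge^{k-1}Dg_x^n\|+n\chi\},$$
$$\Phi_n^-(x)=\max\{\log\|\wedge^l(Dg_x^n)^{-1}\|,\ \log\|\wedge^{l-1}(Dg_x^n)^{-1}\|+n\chi\}.$$
These functions are continuous in $(g,x)$ and subadditive along orbits.

Call $x\in K_g$ *regular* if it is Oseledets regular with $k$ positive and $l$ negative exponents. At such a point let $u_n$ and $s_n$ be the logarithms of the Jacobians of $Dg^n$ on $E^u$ and $E^s$. Define the *defect*
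$$w_n=(\Phi_n^+-u_n)+(\Phi_n^-+s_n).$$
Both brackets are nonnegative. The sequence $w_n$ is subadditive, and $w_n\le Cn$.

Given $m$ and a continuous map $g'$, put $V_{g'}=\bigcap_{0\le i<m}g'^{-i}V$. For the iterate $g'^m$, we define $\mathcal M$, $P$ and $P_\varepsilon$ with $V_{g'}$ in place of $V$.

**Lemma 4.** *After shrinking $\mathcal U$, there are $m\ge1$ and $0<H_0<H:=mh(f)$ such that $\kappa:=m\chi/(q+2)\ge20$ and the following holds. If $g\in\mathcal U$ and $\nu\in\mathcal M(g^m)$ is ergodic with $h(g^m,\nu)>H_0$, then $\nu$ is carried by regular points and*
$$\int w_m\,d\nu\le\kappa/20 .$$

*Proof.* Put $S=S^++S^-$ and $\eta=\chi/(40(q+2))$. Let $\mathcal L$ be the set of limits $\mu$ of maximizing sequences. A diagonal argument shows that $\mathcal L$ is compact and, by Lemma 3(3), that $S(f,\cdot)$ is continuous on $\mathcal L$.

For $g=f$ and $\mu\in\mathcal L$, the numbers $\frac1n\int\Phi_n\,d\mu$ decrease to $S(f,\mu)$ along $n=2^j$, by Lemma 3(2). Dini's theorem gives one $n$ with $\frac1n\int\Phi_n\,d\mu-S(f,\mu)<\eta$ for all $\mu\in\mathcal L$.

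It follows that, for a smaller $\mathcal U$ and some $h_0\in(0,h(f))$, every ergodic $\bar\nu\in\mathcal M(g)$ with $g\in\mathcal U$ and $h(g,\bar\nu)>h_0$ is carried by regular points and satisfies
$$\frac1n\int w_n\,d\bar\nu=\frac1n\int\Phi_n\,d\bar\nu-S(g,\bar\nu)<\eta .$$
Otherwise counterexamples would form a maximizing sequence, contradicting Lemma 3 and the choice of $n$.

Let $m$ be a multiple of $n$. Cut $[0,m)$ into blocks of length $n$ starting at an offset $i\in[0,n)$, with two end pieces of total length $n$. Subadditivity and averaging over $i$ give
$$w_m\le Cn+\frac1n\sum_{j<m}w_n\circ g^j.$$
Put $H_0=mh_0$. For $\nu$ as in the statement, $\bar\nu=\frac1m\sum_{j<m}g^j_*\nu$ is $g$-ergodic with entropy greater than $h_0$. Hence $\int w_m\,d\nu\le Cn+\eta m$. For large $m$ this is at most $2\eta m=\kappa/20$. ∎

Fix this $m$. Write $F=g^m$, and write $\Phi,w,u,s$ for $\Phi_m,w_m,u_m,s_m$. The least singular value of $DF|_{E^u}$ is at least $e^u/\|\wedge^{k-1}DF\|$. Together with the analogous bound for the inverse on $E^s$, this gives
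$$\|(DF|_{E^u(x)})^{-1}\|,\ \|DF|_{E^s(x)}\|\ \le\ e^{w(x)-(q+2)\kappa}. \tag{3}$$

## 4. Uniform charts and shadowing

### Good times

For regular $x$ put
$$a(x)=\sup_{n\ge0}\sum_{i=1}^n\big(w(F^{-i}x)-\kappa\big),\qquad b(x)=\sup_{n\ge0}\sum_{i=0}^{n-1}\big(w(F^ix)-\kappa\big).$$
Let $\Lambda=\{a=b=0\}$ be the set of two-sided Pliss points, and let
$$\tau(x)=\min\{|i|:F^ix\in\Lambda\}.$$
For $\nu$ as in Lemma 4, the maximal ergodic theorem gives $\nu(\Lambda)\ge9/10$. Below, $a$, $b$ and the charts are used only at points with $\tau<\infty$. From the definitions,
$$a\circ F=\max(0,\,a+w-\kappa),\qquad b=\max(0,\,b\circ F+w-\kappa). \tag{4}$$
Let $I$ be $[0,n)$ or $[-n,0)$. Enlarging $I$ to reach the nearest visit to $\Lambda$, and splitting it there, gives
$$\sum_{i\in I}w(F^ix)\le\kappa(n+\tau(x)),\qquad\text{hence}\qquad 0\le a,b\le\kappa\tau. \tag{5}$$

A *segment* is an orbit piece $x,Fx,\dots,F^nx$, with $n\ge1$ and both ends in $\Lambda$. It is an *excursion* if it has no other point in $\Lambda$.

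**Lemma 5.** *Every excursion of length $n$ satisfies $\sum_{i<n}w(F^ix)\ge\kappa(n-1)/2$.*

*Proof.* By (4), $a\circ F-a\le w-\kappa\mathbf 1_{\{a\circ F>0\}}$ and $b-b\circ F\le w-\kappa\mathbf 1_{\{b>0\}}$. Sum both inequalities along the excursion. The left sides telescope to zero, and each of the $n-1$ interior points has $a>0$ or $b>0$. ∎

### Charts

On $\mathbb R^k\times\mathbb R^l$ use the norm $|v|=\max(|v^u|,|v^s|)$. Determinants and norms of exterior powers refer to the Euclidean structure. Choose Borel frames $B_x:\mathbb R^k\times\mathbb R^l\to T_xM$ that map the two factors isometrically onto $E^u(x)$ and $E^s(x)$. We claim that
$$\|B_x^{-1}\|\le Ce^{\kappa\tau(x)}. \tag{6}$$

Put $\vartheta(x)=|\det B_x|$. Since $\|B_x\|\le2$, we have $\|B_x^{-1}\|\le C/\vartheta(x)$. Also $e^{u+s}\,\vartheta\circ F=|\det DF|\,\vartheta$ and $|\det DF|=\|\wedge^kDF\|/\|\wedge^l(DF)^{-1}\|$. Thus
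$$\log\vartheta\circ F-\log\vartheta=\big(\log\|\wedge^kDF\|-u\big)-\big(\log\|\wedge^l(DF)^{-1}\|+s\big).$$
Both brackets lie in $[0,w]$. So $\log\vartheta$ changes by at most $\kappa\tau(x)$ between $x$ and the nearest visit to $\Lambda$.

On $\Lambda$ we have $w\le\kappa$. By (3), unit vectors $e\in E^u$ and $e'\in E^s$ then satisfy $|DF(e-e')|\ge1$. Hence the angle between $E^u$ and $E^s$, and therefore $\vartheta$, is bounded below on $\Lambda$. This proves (6).

Define
$$\Psi_x(v)=\exp_xB_x\big(e^{-a(x)}v^u,\ e^{-b(x)}v^s\big).$$
Then $d(\Psi_x(v),x)\le2|v|$. By (5) and (6), there is a uniform $L\ge1$ such that $\Psi_x^{-1}$ is $Le^{2\kappa\tau(x)}$-Lipschitz on a ball of fixed radius about $x$.

The derivative of $\Psi_{Fx}^{-1}F\Psi_x$ at $0$ is a block matrix $A_x=\operatorname{diag}(A_x^u,A_x^s)$. Its blocks are $e^{a(Fx)-a(x)}DF|_{E^u}$ and $e^{b(Fx)-b(x)}DF|_{E^s}$, read in the frames. By (3) and (4),
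$$\|(A_x^u)^{-1}\|,\ \|A_x^s\|\le e^{-(q+1)\kappa},\qquad\|A_x^{\pm1}\|\le C. \tag{7}$$

The pairs $(x,B_x)$ with $x\in\Lambda$ lie in a compact set of frames that does not depend on $g$. We will partition this set into $R$ small Borel pieces. This partitions $\Lambda$ into $R$ *cells*, some possibly empty.

Write $x\to y$ if $y=Fx$, or if $Fx$ and $y$ lie in the same cell. In that case put $F_{xy}=\Psi_y^{-1}F\Psi_x$. We choose parameters in the following order, all independently of $g$.

**Choice of $\theta$.** Take $0<\theta\le e^{-q\kappa}/4$ so small that every matrix $A'$ with $\|A'-A_x\|\le\theta$ is invertible and satisfies
$$\|\wedge^kA'\|\le2|\det A_x^u|,\qquad\|\wedge^lA'^{-1}\|\le2/|\det A_x^s|. \tag{8}$$
This is possible by (7), since $A'=A_x$ gives equality without the factor $2$.

**Choice of $r_1$.** The maps $\exp_y^{-1}F\exp_x$ have uniformly $\gamma$-Hölder derivatives near $0$, and $\tau(y)\le\tau(x)+1$. So
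$$\|DF_{xy}(v)-DF_{xy}(0)\|\le Ce^{2\kappa\tau(x)}|v|^\gamma.$$
Since $(q-2)\gamma=2$, there is $r_1\in(0,\frac12]$ such that this is at most $\theta/2$ for $|v|\le r_1e^{-(q-2)\kappa\tau(x)}$.

**Choice of $\rho$.** Take $0<\rho\le\min(1/9,\ r_1/(10L))$ such that $\Phi$ varies by at most $1$ over distances at most $2\rho$. Take $\rho$ and $\delta_0$ also so small that the closed $2\rho$-neighbourhood of $K_g$ lies in $V_{g'}$ whenever $d(g,g')\le\delta_0$.

**Choice of the cells.** On $\Lambda$ we have $\Psi_x=\exp_xB_x$. So, as the cells shrink, the 1-jet of $\Psi_y^{-1}\Psi_{Fx}$ at $0$ tends uniformly to that of the identity. Fix cells so small that, whenever $x\to y$,
$$|F_{xy}(0)|\le\rho/4,\qquad\|DF_{xy}(v)-A_x\|\le\theta\quad\text{for }|v|\le r_1e^{-(q-2)\kappa\tau(x)}. \tag{9}$$
Note that $F_{xy}(0)=0$ when $y=Fx$. The number $R$ of cells is now fixed, independently of $g\in\mathcal U$.

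**Lemma 6 (expansivity).** *If $d(F^ix,F^iy)\le10\rho\,e^{-q\kappa\tau(F^ix)}$ for $0\le i\le n$, then $d(F^ix,F^iy)\le2^{-\min(i,n-i)}$ for $0\le i\le n$.*

*Proof.* The vectors $v_i=\Psi_{F^ix}^{-1}(F^iy)$ lie in the range where (9) holds. So $|v_{i+1}-A_{F^ix}v_i|\le\theta|v_i|$. By (7), we always have $|v_{i+1}^s|\le|v_i|/2$, and we have $|v_{i+1}^u|\ge2|v_i|$ when $|v_i^u|\ge|v_i^s|$.

Thus the condition $|v_i^u|\ge|v_i^s|$ persists forward in time. If it holds at time $i$, the norm at least doubles at each later step. If it fails at time $i$, the norm at least halves at each earlier step. Finally, $|v_0|,|v_n|\le\frac12$. ∎

### Chains

A *chain* is a sequence of segments, each ending in the cell where the next one begins. Let $n$ be its total length. It defines points $x_0\to x_1\to\dots\to x_n$, where at each junction we keep the initial point of the later segment. Its set of *marks* $J\subset[0,n]$ consists of $0$, $n$ and the junction times. It is *closed at* the cell $\xi$ if $x_0,x_n\in\xi$.

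For $N\in\mathbb N\cup\{\infty\}$, an *$N$-chain* is a chain with $\tau(x_i)\le N$ for all $i$. We give it the weights
$$\rho_i=\rho\exp\big(-q\kappa\min\{N,\operatorname{dist}(i,J)\}\big).$$
These depend only on $N$ and $J$. Put
$$\varepsilon_N=\rho e^{-q\kappa N},\qquad\delta_N=\rho e^{-(q+2)\kappa N}/(4L)\qquad(N\ge1),$$
with $\varepsilon_\infty=\delta_\infty=0$. Then
$$\varepsilon_N\le\rho_i\le\rho e^{-q\kappa\tau(x_i)},\qquad e^{-q\kappa}\le\rho_{i+1}/\rho_i\le e^{q\kappa}. \tag{10}$$

**Lemma 7 (shadowing).** *Let $G$ be continuous with $d(F,G)\le\delta_N$. Every finite $N$-chain has a $G$-shadow, that is, a point $z$ with $G^iz=\Psi_{x_i}(v_i)$ and $|v_i|\le\rho_i$ for all $i$. In particular, $d(G^iz,x_i)\le2\rho_i$.*

*Proof.* Write $\Psi_{x_{i+1}}^{-1}G\Psi_{x_i}=A_{x_i}+\mathcal R_i$. For $|v|\le\rho_i$, (9) and (10) give
$$|\mathcal R_i(v)|\le\theta\rho_i+\tfrac\rho4\mathbf 1_{\{i+1\in J\}}+Le^{2\kappa\tau(x_{i+1})}\delta_N\le\tfrac34\rho_{i+1}.$$
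On $\prod_{i=0}^n\{|v_i|\le\rho_i\}$ define a continuous map $v\mapsto\tilde v$ by $\tilde v_0^s=0$, $\tilde v_n^u=0$ and
$$\tilde v_{i+1}^s=A_{x_i}^sv_i^s+\mathcal R_i^s(v_i),\qquad\tilde v_i^u=(A_{x_i}^u)^{-1}\big(v_{i+1}^u-\mathcal R_i^u(v_i)\big).$$
By (7) and (10), $|\tilde v_{i+1}^s|\le(e^{-\kappa}+\frac34)\rho_{i+1}$ and $|\tilde v_i^u|\le2e^{-\kappa}\rho_i$. So the product is mapped into itself. Brouwer's theorem gives a fixed point, and we take $z=\Psi_{x_0}(v_0)$. ∎

By compactness, one-sided infinite chains also have shadows.

## 5. The uniform pressure inequality

We first show that chains of long excursions have an entropy gap.

**Lemma 8.** *Fix a cell $\xi$, a length $T$ and a set of marks $J$ with $\#J-1\le T/2$. Consider the $\infty$-chains closed at $\xi$, with marks $J$, all of whose segments are excursions. There is a family $E$ of at most $e^{H_0T}$ such chains with the following property: every such chain $(x_i)$ has a representative $(x_i')\in E$ with $d(x_i,x_i')\le5\rho_i$ for $0\le i<T$.*

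*Proof.* Let $E$ be any finite family of such chains in which every two satisfy $d(x_i,x_i')>5\rho_i$ for some $i<T$. It suffices to prove $\#E\le e^{H_0T}$, since a maximal such family then has the required property.

Let $Z$ be the set of all $F$-shadows of infinite concatenations of members of $E$. The weights of these concatenations are $T$-periodic. So $Z$ is compact and $F^TZ\subset Z$. The set $Y=\bigcup_{i<T}F^iZ$ is compact, forward invariant and contained in $V_g$.

Concatenations that differ among their first $j$ members have $(jT,\min_i\rho_i)$-separated shadows. Hence $h_{\rm top}(F|_Y)\ge\frac1T\log\#E$.

Suppose $\#E>e^{H_0T}$. Then $Y$ carries an ergodic measure $\nu$ with $h(F,\nu)>H_0$. Let $z\in Z$ shadow $(x_i)$, and let $n=jT$. The chain rule in the charts, with (8) and (9), gives
$$\log\|\wedge^kDF_z^n\|+\log\|\wedge^l(DF_z^n)^{-1}\|\le O(1)+\sum_{i<n}\log\frac{4|\det A_{x_i}^u|}{|\det A_{x_i}^s|}.$$
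The factors involving $a$ and $b$ telescope on each segment, and $u-s=\Phi-w$. So the last sum equals $\sum_{i<n}\big(\log4+\Phi(x_i)-w(x_i)\big)$.

Lemma 5 and the bound $\#J-1\le T/2$ give $\sum_{i<n}w(x_i)\ge\kappa n/4$. Also $\Phi(x_i)\le\Phi(F^iz)+1$. The sum is therefore at most
$$\sum_{i<n}\Phi(F^iz)+n(3-\kappa/4).$$
Choose $z$ on the orbit of a $\nu$-typical point, divide by $n$ and let $j\to\infty$. The left side tends to $\int(u-s)\,d\nu=\int(\Phi-w)\,d\nu$. We obtain $\int w\,d\nu\ge\kappa/4-3>\kappa/20$, contradicting Lemma 4. ∎

Put $\Delta=(H-H_0)/8$.

**Proposition 9.** *Let $4R\le N<\infty$, $g\in\mathcal U$ and $F=g^m$. Let $G=g'^m$, where $g'$ is continuous, $d(g,g')\le\delta_0$ and $d(F,G)\le\delta_N$. Let $\phi$ be 1-Lipschitz with $\|\phi\|_\infty\le\Delta$. Then every ergodic $\nu\in\mathcal M(F)$ with $h(F,\nu)>H_0$ satisfies*
$$h(F,\nu)+\int\phi\,d\nu+\Delta\,\nu(\tau>N)\le\max\{P_{\varepsilon_N}(G,\phi),\ H_0+3\Delta\}+Ce^{-cN}. \tag{11}$$

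*Proof.* Fix $\zeta>0$ and a number $Q$ larger than the maximum in (11). For each $j\geq 1$, let $E_j$ be a maximal $(j,\varepsilon_N)$-separated set for $G$ in $\bigcap_{i<j}G^{-i}V_{g'}$. There is $\Gamma\ge1$, which may depend on all the data but not on $j$, such that
$$\sum_{z\in E_j}\exp\sum_{i<j}\phi(G^iz)\le\Gamma e^{jQ}. \tag{12}$$

Put $\tilde\phi=\phi+\Delta\mathbf 1_{\{\tau>N\}}$, and choose a cell $\xi_*$ of positive $\nu$-measure. Let
$$X_n=\Big\{x\in\xi_*\cap F^{-n}\xi_*:\ \sum_{i<n}\tilde\phi(F^ix)\ge n\Big(\int\tilde\phi\,d\nu-\zeta\Big)\Big\}.$$
By ergodicity, $\nu(X_n)\ge\nu(\xi_*)^2/3$ for infinitely many $n$. We consider only these $n$. We will give each $x\in X_n$ a code, and count the codes in two ways.

**Step 1: loop erasure.** Cut $x,\dots,F^nx$ into excursions, and view them as the edges of a closed path whose vertices are cells. Call an excursion *long* if its length exceeds $N$, and let $\ell$ be the number of long excursions. They separate $\ell+1$ runs of short excursions, some possibly empty.

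Process each run as follows. Starting at the current cell, group all excursions up to the run's last visit to that cell into one *loop*, omitting it if it is empty. If the run has not ended, keep the next excursion and repeat from its endpoint. No cell is current twice, so at most $R-1$ excursions are kept in each run.

The long and the kept excursions, taken in order, form the *skeleton*. It is empty if $\ell=0$, and otherwise it is a chain closed at $\xi_*$. Its length $T$ is at least $\ell N$. If $\ell\ge1$, the number of its excursions is at most
$$\ell+(\ell+1)(R-1)\le2R\ell\le2RT/N\le T/2. \tag{13}$$

For each cell $\xi$, the loops at $\xi$, taken in order, form an $N$-chain in which each loop counts as one segment. Call it the *stream* at $\xi$, and let $n_\xi$ be its length. Then $T+\sum_\xi n_\xi=n$.

The *pattern* of $x$ is the resulting partition of $[0,n)$ into intervals, each labelled either as a skeleton excursion or as a loop at a specified cell. No two loops are adjacent. So by (13), the number $p$ of intervals satisfies
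$$p-1\le4RT/N. \tag{14}$$
This also holds if $\ell=0$, when $p=1$.

**Step 2: the code.** The code of $x$ consists of:

* its pattern;
* a representative of its skeleton, given by Lemma 8, if $T>0$;
* for each nonempty stream, a point $z_\xi\in E_{n_\xi}$ whose $G$-orbit stays within $\varepsilon_N$ of a $G$-shadow of that stream for $n_\xi$ steps.

The points $z_\xi$ exist by Lemma 7, the choice of $\rho$ and the maximality of $E_{n_\xi}$. The $G$-orbit of $z_\xi$ follows the stream within $3\rho_i$.

The weights of the skeleton and of the streams depend only on the pattern. So if $x$ and $y$ have the same code, their orbits are within $10\rho_i$ of each other on the skeleton and within $6\rho_i$ on the streams. By (10),
$$d(F^ix,F^iy)\le10\rho\,e^{-q\kappa\tau(F^ix)}\qquad(0\le i<n).$$

**Step 3: lower bound.** Let $\mathcal N_n$ be the number of codes that occur. Given $\varepsilon>0$, choose $i_0$ with $2^{-i_0}<\varepsilon$. By Step 2 and Lemma 6, the set $F^{i_0}X_n$ is covered by $\mathcal N_n$ Bowen balls of length $n-2i_0$ and radius $\varepsilon$.

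Katok's formula [Ka, Theorem 1.1] concerns the least number of $(n,\varepsilon)$-Bowen balls needed to cover a set of measure at least a fixed constant in $(0,1)$. It states that the lower exponential growth rate of this number tends to $h(F,\nu)$ as $\varepsilon\to0$. Therefore
$$\liminf_n\tfrac1n\log\mathcal N_n\ge h(F,\nu). \tag{15}$$

**Step 4: upper bound.** On the skeleton $\tilde\phi\le2\Delta$, and on the loops $\tilde\phi=\phi$. The weights along a loop of length $j$ sum to at most $j\varepsilon_N+3\rho$. Since $\phi$ is 1-Lipschitz and $9\rho\le1$,
$$\sum_{i<n}\tilde\phi(F^ix)\le2\Delta T+\sum_\xi\sum_{i<n_\xi}\phi(G^iz_\xi)+3n\varepsilon_N+p .$$
The right side depends only on the code. Exponentiate it and sum over the codes with a given pattern. By Lemma 8, (12) and $Q>H_0+3\Delta$, the result is at most
$$e^{(H_0+2\Delta)T}\,\Gamma^Re^{(n-T)Q}\,e^{3n\varepsilon_N+p}\le\Gamma^Re^{n(Q+3\varepsilon_N)}e^{p-\Delta T}.$$
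The uncontrolled constant $\Gamma$ occurs at most $R$ times, however many loops there are.

There are at most $\binom{n-1}{p-1}(R+1)^p$ patterns with $p$ intervals. By (14),
$$\sum_{\text{patterns}}e^{p-\Delta T}\le e(R+1)\Big(1+e(R+1)e^{-\Delta N/(4R)}\Big)^{n-1}.$$
By the definition of $X_n$, it follows that
$$\limsup_n\tfrac1n\log\mathcal N_n+\int\tilde\phi\,d\nu-\zeta\le Q+3\varepsilon_N+e(R+1)e^{-\Delta N/(4R)}.$$
Combine this with (15). Then let $\zeta\to0$ and let $Q$ decrease to the maximum in (11). ∎

## 6. Proof of Theorem 1

Choose $t_0$ so small that $\phi=\sum_{i<m}\psi\circ g^i$ is 1-Lipschitz with $\|\phi\|_\infty\le\Delta$, for all $g\in\mathcal U$ and all $\psi$ as in the theorem. An $(n,\varepsilon)$-separated set for $G=g'^m$ is $(mn,\varepsilon)$-separated for $g'$. Also $d(g^i,g'^i)\le C_1d(g,g')$ for $i\le m$, with a uniform $C_1\ge1$. Hence
$$P(F,\phi)=mP(g,\psi),\qquad P_\varepsilon(G,\phi)\le mP_\varepsilon(g',\psi)+C\operatorname{Lip}(\psi)\,d(g,g'). \tag{16}$$

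Fix $N_0\ge4R$ so that the error term in (11) is at most $\Delta$ for $N\ge N_0$. First apply Proposition 9 to the pair $(f,g)$ in place of $(g,g')$, with $\phi=0$ and $N=N_0$. For $g$ close to $f$, taking the supremum over $\nu$ gives
$$H\le\max\{mh(g),\,H_0+3\Delta\}+\Delta .$$
So, after shrinking $\mathcal U$, we have $mh(g)\ge H_0+7\Delta$ for all $g\in\mathcal U$.

Consequently $P(F,\phi)\ge H_0+6\Delta$. Ergodic measures of entropy at most $H_0$ contribute at most $H_0+\Delta$ to this supremum, so they can be ignored. Take the supremum over the remaining ergodic measures in (11). For $N\ge N_0$ the maximum on the right must be attained by its first entry. Thus
$$P(F,\phi)\le P_{\varepsilon_N}(G,\phi)+Ce^{-cN}\qquad\text{if }N\ge N_0\text{ and }d(F,G)\le\delta_N. \tag{17}$$

Put $\delta=\varepsilon+d(g,g')$, and let $N$ be the largest integer with $C_1\delta\le\delta_N$. If $\delta_0$ is small enough, then $N\ge N_0$. Since $\varepsilon\le\varepsilon_N$, we have $P_{\varepsilon_N}\le P_\varepsilon$. By the maximality of $N$, we have $e^{-cN}\le C\delta^\alpha$ with $\alpha=\min\{1,\,c/((q+2)\kappa)\}$. Now (16) and (17) give (1).

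Finally, shrink $\mathcal U$ to have $C^0$ diameter less than $\delta_0$. Use $P_\varepsilon\le P$, let $\varepsilon\to0$, and exchange $g$ and $g'$. This gives
$$|P(g,\psi)-P(g',\psi)|\le C\,d(g,g')^\alpha\qquad(g,g'\in\mathcal U). \tag{18}$$
The last assertion of the theorem is (1) with $g'=g$ and $\psi=0$. ∎

Proposition 9 also gives uniform exponential tails. Let $g\in\mathcal U$, and let $\nu\in\mathcal M(g)$ have entropy $h(g)$. Almost all its $F$-ergodic components have entropy $mh(g)$. Applying (11) to them, with $G=F$ and $\phi=0$, gives
$$\nu(\tau>N)\le Ce^{-cN}. \tag{19}$$

## 7. Proof of Theorem 2

The map $f$ is SPR in the sense of [BCS2]. In case (b) this is [BLT, Theorem B]. In case (a) it follows from [BCS2, Theorem B], whose hypotheses are Lemma 3(2) and (3) for $g_j=f$. We use two facts about SPR diffeomorphisms from [BCS2, §1].

* The ergodic measures with entropy close enough to $h(f)$ are carried by finitely many SPR Borel homoclinic classes. Each such class $X$ has a unique local MME $\mu_X$.
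* Every invariant measure $\nu$ on $X$ satisfies $W_1(\nu,\mu_X)\le C\sqrt{h(f,\mu_X)-h(f,\nu)}$. This is the smooth version of the Rühr–Sarig inequality.

Hence $\mathcal E$ is a finite-dimensional simplex, and $W_1(\nu,\mathcal E)\le C\sqrt{h(f)-h(f,\nu)}$ for every ergodic $\nu\in\mathcal M(f)$. For measures whose entropy is bounded away from $h(f)$, this holds after enlarging $C$.

**Proof of (2).** Let $\mathcal F$ be the compact convex set of 1-Lipschitz functions vanishing at a fixed point of $M$. For $\psi\in\mathcal F$ put $I(\psi)=\max_{\mu\in\mathcal E}\int\psi\,d\mu$. For $t>0$,
$$P(f,t\psi)\le h(f)+tI(\psi)+\sup_{y\ge0}(Ct\sqrt y-y)\le h(f)+tI(\psi)+Ct^2 .$$
There is $t_1>0$ such that (18) applies to $t\psi$ for all $\psi\in\mathcal F$ and $0\le t\le t_1$. For $\nu\in\mathcal M(g)$ we get
$$h(g,\nu)+t\int\psi\,d\nu\le P(g,t\psi)\le h(g)+tI(\psi)+Ct^2+C\,d(f,g)^\alpha .$$
Put $\mathcal D=h(g)-h(g,\nu)+d(f,g)^\alpha$. Then
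$$\int\psi\,d\nu-I(\psi)\le C(\mathcal D/t+t)\qquad(0<t\le t_1).$$
Since $\mathcal D$ is uniformly bounded, optimizing in $t$ gives the bound $C\sqrt{\mathcal D}$. By Kantorovich duality and the minimax theorem,
$$W_1(\nu,\mathcal E)=\max_{\psi\in\mathcal F}\Big(\int\psi\,d\nu-I(\psi)\Big)\le C\sqrt{\mathcal D}.$$

**Lyapunov exponents.** Let $\nu$ be an MME of $g$, and put
$$\varphi_n^g=\log\|\wedge^kDF^{n+1}\|-\log\|\wedge^kDF^n\|.$$
These functions are uniformly bounded. We claim that
$$\Big|\int\varphi_n^g\,d\nu-mS^+(g,\nu)\Big|\le Ce^{-cn}. \tag{20}$$

Suppose $\tau(x)\le n/\dim M$. Write $DF_x^n=B_{F^nx}\operatorname{diag}(U,U')B_x^{-1}$. By (3) and (5),
$$\omega:=\|U^{-1}\|\,\|U'\|\le e^{-2q\kappa n}.$$
Let $\Pi$ be the orthogonal projection of $\wedge^k\mathbb R^{k+l}$ onto the line $\wedge^k(\mathbb R^k\times0)$. Then $\wedge^k\operatorname{diag}(U,U')=\det U\cdot(\Pi+O(\omega))$. The map $\wedge^kB_{F^nx}$ is bounded, and it is isometric on that line. Using (6), we get
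$$\|\wedge^kDF_x^n\|=|\det U|\,\big(\|\Pi\wedge^kB_x^{-1}\|+O(e^{-cn})\big).$$
The number $\|\Pi\wedge^kB_x^{-1}\|$ is at least $1$ and does not depend on $n$. Comparing $n$ with $n+1$ gives $\varphi_n^g(x)=u(F^nx)+O(e^{-cn})$. The remaining points have measure at most $Ce^{-cn}$ by (19), and $\int u\,d\nu=mS^+(g,\nu)$. This proves (20).

Put $\delta=d(f,g)$. By (2) there is $\mu\in\mathcal E$ with $W_1(\nu,\mu)\le C\delta^{\alpha/2}$. The chain rule shows that $\varphi_n^f$ is $\gamma$-Hölder with constant at most $e^{Cn}$, and that
$$\|\varphi_n^g-\varphi_n^f\|_\infty\le e^{Cn}d_{C^1}(f,g)^\gamma.$$
Interpolation gives $d_{C^1}(f,g)\le C\delta^{\gamma/(1+\gamma)}$. Applying (20) to both $(g,\nu)$ and $(f,\mu)$, we obtain
$$|S^+(g,\nu)-S^+(f,\mu)|\le Ce^{-cn}+e^{Cn}\delta^c .$$
Taking $n$ to be a small multiple of $|\log\delta|$ gives the claim for $S^+$. The claim for $S^-$ follows from $S^+-S^-=\int\log|\det Dg|\,d\nu$. ∎

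## 8. Limits of the Hölder estimate

**Proposition 10.** *On any closed surface there are smooth families $(f_t)$ of $C^\infty$ diffeomorphisms, and compact sets $V$ with $K_{f_0}\subset\operatorname{int}V$, of each of the following kinds.*

1. *For any prescribed $\alpha>0$: $h(f_0)=\log2$, and $t\mapsto h(f_t)$ is not $\alpha$-Hölder at $0$.*
2. *$h(f_0)=0$, and $t\mapsto h(f_t)$ is not Hölder at $0$ with any exponent.*

*Proof.* We use a horseshoe with an internal tangency, in the spirit of [Ri]. Fix $\sigma\ge10$, and put
$$R_j=[j-\tfrac2\sigma,\,j+\tfrac2\sigma]\times[-1,2]\quad(j=0,1),\qquad R_2=[0.4,0.6]\times[-0.1,0.1].$$
Define
$$f_t(x,y)=\big(j+\sigma(x-j),\ j+(y-j)/\sigma\big)\quad\text{on }R_j,\ j=0,1,$$
$$f_t(\tfrac12+\xi,\,y)=(t-\xi^2-y,\ \tfrac12+\xi)\quad\text{on }R_2 .$$
These are orientation-preserving embeddings of disjoint discs with disjoint images. By the disc theorem they extend, for small $t$, to a smooth family of compactly supported diffeomorphisms of the plane, and hence of any surface. Let $V=R_0\cup R_1\cup R_2$.

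A point with $x\notin[0,1]$ leaves $V$ in forward time, and a point with $y\notin[0,1]$ leaves it in backward time. So $K_{f_0}\subset[0,1]^2$, which forces $K_{f_0}\cap R_2=\{(\frac12,0)\}$. Thus $K_{f_0}$ consists of the affine horseshoe and one further homoclinic orbit. It lies in $\operatorname{int}V$, and $h(f_0)=\log2$.

Let $t=2\sigma^{-n}$ with $n$ large. We claim that every periodic concatenation of the words $0$, $1$ and $0^n20^n$ is the itinerary of an orbit. This is clear if the symbol $2$ does not occur.

Otherwise, assign an unknown $\xi_i\in[0,\sqrt t]$ to the $i$-th occurrence of $2$ in a period. Between consecutive occurrences, propagate the $x$-coordinates backward and the $y$-coordinates forward, using the contractions $z\mapsto j+(z-j)/\sigma$ of $[0,1]$. Let $X_i$ be the $x$-coordinate just after the $i$-th occurrence, and let $Y_i$ be the $y$-coordinate at that occurrence. Both depend continuously on the unknowns and lie in $[0,\sigma^{-n}]$. The remaining orbit equations are
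$$\xi_i=\sqrt{t-X_i-Y_i}\,,$$
and Brouwer's theorem gives a solution. This proves the claim.

Hence $h(f_t)\ge-\log z$, where $z\in(\frac13,\frac12)$ solves $2z+z^{2n+1}=1$. Therefore
$$h(f_t)-\log2\ \ge\ 1-2z\ \ge\ 3^{-2n-1}=\tfrac13(t/2)^{\log9/\log\sigma}.$$
Taking $\sigma$ large proves item 1.

For item 2, take $V=R_0\cup R_2$. Then $h(f_0)=0$. Concatenating the words $0^{2n+1}$ and $0^n20^n$ gives $h(f_t)\ge(\log2)/(2n+1)$, which is of order $1/|\log t|$. ∎
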